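\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}

\title{Triangles and cubes in polytopes of high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kalai conjectured that a convex polytope of high enough dimension has a face
which is an $\ell$-simplex or a $k$-cube. For arbitrary polytopes this was known
only for $\ell,k\le 2$. We prove it for $\ell=2$ and all $k$: every polytope of
high enough dimension has a triangle or a $k$-cube among its faces. The main
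step is an estimate on flag numbers. It shows that every polytope of high enough
dimension has a $k$-face with $O(k)$ facets and a $k$-face with at most
$C^k\cdot k!$ flags. Both bounds are optimal up to the constants.
\end{abstract}

\section{Introduction}

A polytope can be made arbitrarily complicated, but its faces cannot all be
complicated at once. The oldest instance is the consequence of Euler's relation
that a $3$-polytope has a face with at most five sides. In higher dimensions the
natural tool for such questions is the flag $f$-vector, and progress depends on
knowing which inequalities it satisfies. The first chapter of Slone's
dissertation~\cite{Slone}, joint work with Ehrenborg and Readdy, closes by asking
for such inequalities for polytopal subdivisions, for ways of generating them by
convolution and lifting, and for minimization results. In this paper we study
what they force on a single cell of high dimension.

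Kalai~\cite{Kalai_faces} used convolution to show that every $5$-polytope has a
triangle or a quadrilateral as a face. Let $f(\ell,k)$ be the least $d$ such that
every polytope of dimension at least $d$ has a face which is an $\ell$-simplex or
is combinatorially a $k$-cube. Kalai's \emph{cube--simplex conjecture} states that
$f(\ell,k)$ is always finite. Combining theorems of Nikulin~\cite{Nikulin} and of
Blind and Blind~\cite{Blind}, he settled the case $\ell=2$ for simple polytopes.
De Loera, Fang, Guo, Lu and Zheng~\cite{DeLoera} recently treated simple polytopes
for all $\ell$. They record that for arbitrary polytopes finiteness is known only
when $\ell,k\le2$.

We prove that \emph{$f(2,k)$ is finite for every $k$}; see
Theorem~\ref{theorem_cube}. In fact a $k$-cube appears as soon as the proportion
of flags passing through a triangle is small. The conjecture for $\ell\ge3$
remains open.

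A related question is how small a $k$-face one can guarantee. Meisinger,
Kleinschmidt and Kalai~\cite{MKK} found, by computer, a $3$-face with fewer than
$78$ vertices or facets in every rational $9$-polytope. In~\cite{DeLoera} a
$3$-face with at most $13$ facets is found in every $15$-polytope. We obtain the
correct order of magnitude for all $k$. \emph{Every polytope of high enough
dimension has a $k$-face with at most $242(k+1)$ facets, and one with at most
$11^{k+1}(k+1)!$ flags}; see Theorem~\ref{theorem_small}. Even the simplex has
$k+1$ facets and $(k+1)!$ flags.

Both theorems are proved by examining the smallest members of a class of
counterexamples. If Theorem~\ref{theorem_small} failed, the logarithm of the least
number of flags in rank $n$ would grow at least quadratically in $n$. A linear
inequality, derived in Section~\ref{section_moving} from the hard Lefschetz
theorem, shows that it grows at most about cubically. We rule out everything in
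between with a nonlinear inequality, which lets us delete almost all of the ranks
from a flag at little cost. This occupies Sections~\ref{section_deleting}
and~\ref{section_small}. In Section~\ref{section_cubes} we turn to polytopes with
neither a triangle nor a $k$-cube. Nearly every facet of such a polytope is
disjoint from two others, and this leaves the smallest ones with too few flags.

We end with some open questions.

\section{Preliminaries}

\subsection{Flag numbers}

The \emph{rank} of a polytope $P$ is $\rho(P)=\dim P+1$. We count $\emptyset$ and
$P$ as faces. For faces $G\subseteq F$, the \emph{quotient} $F/G$ is a polytope
whose face lattice is the interval $[G,F]$. Its vertices are the faces of $F$
covering $G$. Two such faces meet only in $G$, so $F/G$ has at most as many
vertices as $P$. Dually, it has at most as many facets.

For a composition $\alpha=(a_1,\dots,a_t)$ of $\rho(P)$, let $f_\alpha(P)$ be the
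number of chains of faces
$\emptyset=F_0\subset F_1\subset\dots\subset F_t=P$ with
$\rho(F_j)-\rho(F_{j-1})=a_j$. Parts equal to zero are ignored, and $1^j$ denotes
a string of $j$ ones. A \emph{flag} is a maximal chain, and
$\Phi(P)=f_{1^{\rho(P)}}(P)$ is the number of flags. Duality reverses
compositions, and refining $\alpha$ does not decrease $f_\alpha$.

We use Kalai's convolution~\cite{Kalai_basis} in the following form. If
$f_\gamma\le C\cdot f_{\gamma'}$ holds for all polytopes, then summing over
quotients gives
$f_{\alpha,\gamma,\alpha'}\le C\cdot f_{\alpha,\gamma',\alpha'}$.
Observe also that if every face of rank $k$ has at least $\phi$ flags, then
\begin{equation}\label{equation_bottom}
\Phi(P)\ge\phi\cdot f_{k,1^{\rho(P)-k}}(P).
\end{equation}

\subsection{Pulling triangulations}

Order the vertices of a polytope, and let $v(G)$ be the first vertex of the face
$G$. Let $F$ be a face of rank $r\ge1$. Call a flag
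$\emptyset=G_0\subset\dots\subset G_r=F$ a \emph{pulling flag} if
$v(G_j)\notin G_{j-1}$ for all $j$. The sets $\{v(G_1),\dots,v(G_r)\}$ arising from
pulling flags are the maximal simplices of a triangulation of $F$, which restricts
to the corresponding triangulation on each face of $F$~\cite{Stanley}. Its
restriction to the boundary of $F$ is isomorphic to the boundary complex of a
simplicial polytope~\cite{McMullen_Shephard}. Note that $v(G_1)$ is the last vertex
of its simplex.

Let $T(F)$ be the set of maximal simplices. For $\sigma\in T(F)$, let $B(\sigma)$
be the set of vertices of $\sigma$ whose opposite facet lies in the boundary of
$F$. The next lemma is the standard decomposition into half-open simplices.

\begin{lemma}\label{lemma_pulling}
We have $|T(F)|\le\Phi(F)\le r!\cdot|T(F)|$. Moreover, there are subsets
$R(\sigma)\subseteq\sigma-B(\sigma)$ with the following properties.
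\begin{enumerate}
\item[(i)] The intervals $[R(\sigma),\sigma]$ are pairwise disjoint.
\item[(ii)] The sets $\sigma-R(\sigma)$ are distinct, and none of them lies in a
face other than $F$ itself.
\item[(iii)] $\sum_{\sigma\in T(F)}\bigl(|B(\sigma)|+2|R(\sigma)|-r\bigr)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first inequality is clear. Given any flag of $F$, we can choose nested
simplices $\sigma_j\in T(G_j)$. They form an ordered maximal simplex which
determines the flag. This gives the second inequality.

Pass to the cone over $F$ in $\R^r$, and pick a generic point $q$ in its interior.
Let $R(\sigma)$ consist of the vertices with negative coefficient when $q$ is
expanded in the basis $\sigma$. It is disjoint from $B(\sigma)$. Let $S$ be a face
of the triangulation, let $x$ be the sum of its vertices, and let $\epsilon>0$ be
small. If $R(\sigma)\subseteq S\subseteq\sigma$, then $x+\epsilon q$ is interior to
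the cone over $\sigma$, which proves~(i). If $S=\sigma-R(\sigma)$, then the same is
true of $x-\epsilon q$. Hence $S$ determines $\sigma$, and
$x=(x-\epsilon q)+\epsilon q$ is interior to the cone over $F$. This proves~(ii).
Finally, an interior wall lies in two simplices, and it is opposite an element of
$R(\sigma)$ in exactly one of them. Counting the facets of all the simplices
gives~(iii).
\end{proof}

We obtain a weak form of McMullen's upper bound theorem~\cite{McMullen_Shephard}.

\begin{corollary}\label{corollary_upper}
A polytope $P$ of rank $n\ge2$ with $N$ facets satisfies
$\Phi(P)\le n!\cdot(11N/n)^{n/2}$.
\end{corollary}

\begin{proof}
Triangulate the dual polytope. A simplex is determined by either of $R(\sigma)$ and
$\sigma-R(\sigma)$. So the number of simplices is at most
$2\sum_{i\le n/2}\binom Ni\le2(2eN/n)^{n/2}\le(11N/n)^{n/2}$.
\end{proof}

\subsection{Intersection cohomology of fans}

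Let $\Sigma$ be the normal fan of a $d$-polytope. Let $A$ and $A_\tau$ be the rings
of polynomial functions on $\R^d$ and on the span of a cone $\tau$, with linear
functions in degree $1$. Barthel, Brasselet, Fieseler and Kaup~\cite{BBFK} and
Bressler and Lunts~\cite{Bressler_Lunts} constructed the intersection cohomology
sheaf $\cL$ on $\Sigma$. It is a sheaf of graded modules over the conewise
polynomial functions, the open sets being the subfans. See~\cite{Braden} for a
survey. Part~(ii) below is Poincar\'e duality for a cone, and part~(iii) follows
from Karu's hard Lefschetz theorem~\cite{Karu}.

\begin{theorem}[Barthel--Brasselet--Fieseler--Kaup, Bressler--Lunts, Karu]
\label{theorem_IH}\leavevmode
\begin{enumerate}
\item[(i)] Restriction of sections of $\cL$ to a smaller subfan is surjective.
\item[(ii)] The kernel $K_\tau$ of $\cL(\tau)\to\cL(\partial\tau)$ is a finitely
generated free $A_\tau$-module. Its generators have degree at most $\dim\tau$, and
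exactly one has degree $\dim\tau$.
\item[(iii)] Let $S=A[y]$ act on $\cL$, with $y$ acting as the support function of
the polytope. Then the $S$-module $\cL(\Sigma)$ is generated in degrees at most
$d/2$.
\end{enumerate}
\end{theorem}

\section{Moving the ranks of a chain}\label{section_moving}

For simple polytopes the next lemma is a known consequence of the $g$-theorem. Its
middle case is dual to the Gr\"unbaum--Kalai--Sarkaria inequality;
see~\cite{Adiprasito}. For related Lefschetz statements on singular toric
varieties, see Kim and Venkatesh~\cite{Kim_Venkatesh}.

\begin{lemma}\label{lemma_move}
If $1\le a\le b$, then every polytope of rank $a+b$ satisfies
$f_{a,b}\le(a+1)\cdot f_{a+1,b-1}$.
\end{lemma}

\begin{proof}
Here $d=a+b-1$, so $b>d/2$. The two flag numbers count the cones of $\Sigma$ of
dimensions $b$ and $b-1$. Let $M_j$ be the $S$-module of sections of $\cL$ over the
cones of dimension at most $j$. Theorem~\ref{theorem_IH}(i) gives exact sequences
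\[
0\longrightarrow\bigoplus_{\dim\tau=j}K_\tau\longrightarrow M_j
\longrightarrow M_{j-1}\longrightarrow0 .
\]
Write $t_q(M)$ for the dimension of $\Tor_q^S(M,\R)$ in degree $b$. By~(i)
and~(iii) we have $t_0(M_b)=0$. The long exact sequences and~(ii) now give
\[
f_{a,b}=\sum_{\dim\tau=b}t_0(K_\tau)\le t_1(M_{b-1})
\le\sum_{\dim\tau\le b-1}t_1(K_\tau).
\]
The ring $A_\tau$ is the quotient of $S$ by $d+1-\dim\tau$ independent linear
forms. Hence $t_1(K_\tau)$ is $d+1-\dim\tau$ times the number of generators of
$K_\tau$ in degree $b-1$. This equals $a+1$ if $\dim\tau=b-1$ and vanishes if
$\dim\tau<b-1$.
\end{proof}

\begin{corollary}\label{corollary_balance}
For every composition $\alpha$ of $n$ with at most $t$ parts there is an integer
$k\ge n/t$ such that $f_\alpha\le n^{tn}\cdot f_{k,1^{n-k}}$ for all polytopes of
rank $n$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lemma_move} as long as some part is smaller than the next one.
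Each move costs a factor of at most $n$ and raises one partial sum, so there are at
most $tn$ moves. At the end the first part is the largest. Refine the other parts.
\end{proof}

\begin{corollary}\label{corollary_crude}
A polytope of rank $n\ge\binom{k+1}2$ satisfies
$\Phi\le(k!)^{k^2}\cdot f_{k,1^{n-k}}$.
\end{corollary}

\begin{proof}
Let $\delta_j=(j,j-1,\dots,1)$, which is empty for $j\le0$. We claim that
$f_{\delta_{j-1},1}\le j!\cdot f_{j,\delta_{j-2}}$. This is trivial for $j=1$, and
the inductive step is
\[
f_{j,\delta_{j-1},1}\le j!\cdot f_{j,j,\delta_{j-2}}
\le(j+1)!\cdot f_{j+1,\delta_{j-1}} .
\]
Using the claim for $j,j-1,\dots,1$ in turn changes $(\delta_{j-1},1^j)$ into
$\delta_j$. Thus $\binom{k+1}2$ steps, each costing at most $k!$, change the first
$\binom{k+1}2$ ones into $\delta_k$. Refine all parts but the first.
\end{proof}

\section{Deleting ranks from a flag}\label{section_deleting}

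\subsection{The merging lemma}

Suppose that the faces of rank $r$ in a polytope with $M$ vertices have, in total,
far more than $M^{r/2}$ flags. Then the simplices triangulating these faces must
have many facets on the boundary, and we can merge several ranks into one part. We
need a weighted version of this observation.

\begin{lemma}\label{lemma_merge}
Let $Q$ be a polytope and let $1\le b\le r\le\rho(Q)$. Declare at most $M$ vertices
of $Q$ to be heavy, where $M\ge1$, and the rest to be light. Let $\omega$ be a
function from the faces of rank $r$ to the interval $[0,U]$. For a face $F'$ of rank
$r-b$ put
\[
\omega'(F')=\min\Bigl(U M^b,\ \sum_{F\supseteq F'}\omega(F)\Bigr).
\]
Then
\[
\sum_F\omega(F)\Phi(F)\le(r+1)!\cdot\Bigl(\sum_{F'}\omega'(F')\Phi(F')
+\sum_F\ \sum_{v\in F\text{ light}}\omega(F)\Phi(F/v)+U M^{(r+b)/2}\Bigr).
\]
\end{lemma}

\begin{proof}
Order the heavy vertices first, and give each simplex $\sigma\in T(F)$ the weight
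$\omega(F)$. Consider three kinds of simplices:
\begin{enumerate}
\item[(1)] all vertices are heavy and $|B(\sigma)|\ge b$;
\item[(2)] some vertex is light;
\item[(3)] all vertices are heavy and $|R(\sigma)|\ge(r-b)/2$.
\end{enumerate}
Any other simplex contributes at most $-1$ to the sum in
Lemma~\ref{lemma_pulling}(iii), and every simplex contributes at most $r$. So these
three kinds make up at least a fraction $1/(r+1)$ of $T(F)$. Since
$\Phi(F)\le r!\cdot|T(F)|$, it suffices to bound their weights by the three terms in
parentheses.

From a simplex $\sigma$ of the first kind remove $b$ vertices of $B(\sigma)$,
leaving $\sigma'$. The corresponding $b$ facets of $\sigma$ span independent facet
hyperplanes of the cone over $F$. These cut out a face $F'$ of rank $r-b$, and
$\sigma'\in T(F')$. Now fix $F'$ and $\sigma'$. By Lemma~\ref{lemma_pulling}(i),
each $F$ has at most one simplex leading to $\sigma'$. There are also at most $M^b$
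such simplices in all. So their weight is at most $\omega'(F')$. Finally,
$|T(F')|\le\Phi(F')$.

The last vertex of a simplex of the second kind is light, so its pulling flag
begins with a light vertex. This gives the second term.

For a simplex of the third kind, $\sigma-R(\sigma)$ is a non-empty set of at most
$(r+b)/2$ heavy vertices. By Lemma~\ref{lemma_pulling}(ii) it determines $F$, as the
smallest face containing it, and then $\sigma$. There are at most $M^{(r+b)/2}$
such sets.
\end{proof}

\subsection{Chains with a bounded number of ranks}

Call a sequence of triples $(Q,n,V)$ \emph{admissible} if $Q$ is a polytope of rank
at most $n$ with at most $e^V$ vertices, and
\[
n\to\infty,\qquad V/(n\log n)\to\infty .
\]
Note that $\Phi(Q)\le e^{nV}$. Asymptotic notation refers to the sequence. A
statement which holds along every admissible sequence holds uniformly in $Q$.

\begin{proposition}\label{proposition_round}
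Fix an integer $m\ge2$ and a real number $0<\eta<1$. Let
$L=\lceil\log_2(2/\eta)\rceil$. Along an admissible sequence we have
\[
\Phi(Q)\le e^{(\eta+o(1))nV}\cdot f_\alpha(Q),
\]
where $\alpha$ is a concatenation, in some order, of at most $mL+1$ single parts and
at most $L$ strings of ones, each string having length at most $9n/m$.
\end{proposition}

The idea is to work from the top of the face lattice down. At stage $j$ we find a
level at which a typical face has at most about $e^{\beta_j}$ covers that matter,
and we apply Lemma~\ref{lemma_merge} above that level. An unmerged stretch is left
behind and carried to the next stage. Because $\beta_j$ increases slowly, this
stretch is still short after $m$ stages, and we then set it aside.

\begin{proof}
Let $J=mL$, and define $\xi$ by $\xi^{J+3}=V/(n\log n)$, so that $\xi\to\infty$. For
$0\le j\le J$ put
\[
\beta_j=(1+1/m)^j\cdot\eta V,\qquad\lambda_j=\xi^{j+1},\qquad\kappa=V/\xi .
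\]
Then $\beta_J\ge2V$, $\kappa=o(\beta_j)$ and $\kappa/\lambda_j\ge\xi\cdot n\log n$.

\smallskip\noindent\textbf{Step 1: States.}
A \emph{state} consists of a rank $l$, a number $z\ge0$, a composition $\alpha$ of
$\rho(Q)-l$, and a non-zero function $\omega$ from the faces of rank $l$ to
$\{0\}\cup[1,e^z]$, such that
\begin{equation}\label{equation_state}
\omega(F)\le e^{\eta nV}\cdot f_\alpha(Q/F).
\end{equation}
For a face $G$ of rank at most $l$ define
\[
W(G)=\sum_{F\supseteq G}\omega(F)\Phi(F/G),\qquad Z=W(\emptyset),\qquad
Z(a,x)=\sum_{\rho(G)=a,\ W(G)\le e^x}\Phi(G)W(G).
\]
If $\rho(G)<l$, then $W(G)$ is the sum of $W$ over the covers of $G$. The sum of
$\Phi(G)W(G)$ over all faces of any one rank is $Z$.

We construct states indexed by $j=0,\dots,J+1$. The first has $l_0=\rho(Q)$,
$z_0=0$ and $\omega_0=1$, so $Z_0=\Phi(Q)$. Our operations never increase $l$ or any
value of $W$. In particular $Z_j\le e^{nV}$.

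Given state $j$, consider the pairs $(a,x)$ with $0\le a\le l_j$ and $Z_j(a,x)>0$.
They all have $x\ge0$. Choose among them a pair $(a_j,x_j)$ which minimizes
\begin{equation}\label{equation_objective}
x+\beta_j\cdot a+\lambda_j\cdot\log\bigl(Z_j/Z_j(a,x)\bigr).
\end{equation}
Put $r_j=l_j-a_j$, $Z_j^*=Z_j(a_j,x_j)$ and $c_j=\log(Z_j/Z_j^*)$. Let $\cG_j$ be the
set of faces of rank $a_j$ with $W_j(G)\le e^{x_j}$. Comparison with the pair
$(0,\log Z_j)$ gives
\begin{equation}\label{equation_cost}
x_j+\beta_ja_j+\lambda_jc_j\le\log Z_j,\qquad\text{hence}\qquad c_j\le nV/\lambda_j.
\end{equation}

We use two operations at stage $j$. To \emph{merge by $b$}, replace $l$ by $l-b$,
$z$ by $z+(\beta_j+\kappa)b$, $\alpha$ by $(b,\alpha)$, and $\omega$ by the function
$\omega'$ of Lemma~\ref{lemma_merge} with $U=e^z$ and $M=e^{\beta_j+\kappa}$. Merging
by $0$ does nothing. To \emph{cut}, replace $\alpha$ by $(1^{l-a_j},\alpha)$, $l$ by
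$a_j$, $z$ by $x_j$, and $\omega$ by the function which equals the current $W$ on
$\cG_j$ and is zero elsewhere. Both operations preserve~\eqref{equation_state}, and
neither increases $W$.

At stage $0$ we only cut. Comparison with the pair $(l_0,0)$ gives
$x_0\le\eta nV$. So~\eqref{equation_state} remains true if we record the single part
$r_0$ instead of $1^{r_0}$, and we do so.

At stage $j\ge1$ let $b_j$ be the largest integer $b$ with $1\le b\le r_j$ and
\begin{equation}\label{equation_b}
z_j+(\beta_j+\kappa)(r_j+b)/2\le x_j-2\kappa ,
\end{equation}
or $b_j=0$ if there is none. We merge by $b_j$. If $m$ divides $j$, we then cut.
Setting $i_j=\max\bigl(0,\ r_j-(x_j-z_j)/\beta_j\bigr)$, we see
from~\eqref{equation_b} that
\begin{equation}\label{equation_leftover}
r_j-b_j\le2i_j+o(n).
\end{equation}

\smallskip\noindent\textbf{Step 2: Little weight is lost.}
We claim that
\begin{equation}\label{equation_mass}
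Z_{j+1}\ge Z_j^*\cdot e^{-O(n\log n)} .
\end{equation}
This is clear if nothing is merged, so let $b_j\ge1$. Minimality
of~\eqref{equation_objective} gives
\[
Z_j(a_j,x_j-\kappa)\le e^{-\kappa/\lambda_j}Z_j^*
\qquad\text{and}\qquad
Z_j(a_j+1,x_j-\beta_j-\kappa)\le e^{-\kappa/\lambda_j}Z_j^* .
\]
Let $G\in\cG_j$ satisfy $W_j(G)>e^{x_j-\kappa}$. Call a cover $G'$ of $G$ heavy if
$W_j(G')>e^{x_j-\beta_j-\kappa}$. There are at most $e^{\beta_j+\kappa}$ heavy covers,
so Lemma~\ref{lemma_merge} applies to $Q/G$. Its left-hand side is $W_j(G)$. Its first
term is the value $W'(G)$ of $W$ after the merge. Its second term is the sum of $W_j$
over the light covers. By~\eqref{equation_b}, its third term is at most
$e^{-\kappa}W_j(G)$. Multiply by $\Phi(G)$ and sum over these faces $G$ to obtain
\[
(1-e^{-\kappa/\lambda_j})Z_j^*\le(r_j+1)!\cdot\Bigl(\sum_{G\in\cG_j}\Phi(G)W'(G)
+e^{-\kappa/\lambda_j}Z_j^*+e^{-\kappa}Z_j^*\Bigr).
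\]
The last two terms are negligible, since $\kappa/\lambda_j\ge\xi\cdot n\log n$. The
sum over $\cG_j$ is at most $Z_{j+1}$, whether or not we cut. This
proves~\eqref{equation_mass}. Together with~\eqref{equation_cost} it shows that
$Z_{J+1}\ge\Phi(Q)\cdot e^{-o(nV)}$.

\smallskip\noindent\textbf{Step 3: Consecutive stages are compatible.}
We claim that for $j<J$,
\begin{equation}\label{equation_stable}
x_j+\beta_ja_j\le x_{j+1}+\beta_ja_{j+1}+o(nV).
\end{equation}
By~\eqref{equation_mass} we have $Z_{j+1}^*\ge e^{-C}Z_j$ with
$C=c_j+c_{j+1}+O(n\log n)$. The faces with $W_j(G)>e^{C+1}W_{j+1}(G)$ contribute at
most $e^{-C-1}Z_j$ to $Z_{j+1}^*$. The other faces of $\cG_{j+1}$ therefore show that
\[
Z_j(a_{j+1},x_{j+1}+C+1)\ge e^{-C-1}Z_j .
\]
Using this pair in~\eqref{equation_objective} gives
\[
x_j+\beta_ja_j\le x_{j+1}+\beta_ja_{j+1}+c_j
+(1+\lambda_j)\bigl(c_{j+1}+O(n\log n)\bigr).
\]
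The error is $o(nV)$ by~\eqref{equation_cost}, because $\lambda_j=o(\lambda_{j+1})$
and $\lambda_j\cdot n\log n=o(V)$.

\smallskip\noindent\textbf{Step 4: The strings of ones are short.}
Let $i_j'=0$ if $m$ divides $j$, and let $i_j'=i_j$ otherwise. By the definition of
the two operations,
\[
z_{j+1}+\beta_jl_{j+1}\le x_j+\beta_ja_j+\beta_ji_j'+o(nV).
\]
With~\eqref{equation_stable} this gives
$z_{j+1}-x_{j+1}+\beta_jr_{j+1}\le\beta_ji_j'+o(nV)$. Add $\beta_jr_{j+1}/m$ to both
sides and divide by $\beta_j$. We get
$(1+1/m)\,i_{j+1}\le i_j'+r_{j+1}/m+o(n)$, and then~\eqref{equation_leftover} yields
\[
(1-1/m)\cdot i_{j+1}\le i_j'+b_{j+1}/m+o(n).
\]
This recursion restarts from zero every $m$ stages. Since $(1-1/m)^{-m}\le4$ and
$\sum_jb_j\le n$, we have $i_j\le4n/m+o(n)$ for all $j\ge1$. A cut at stage $j\ge1$
records $r_j-b_j$ ones, and by~\eqref{equation_leftover} this is eventually at most
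$9n/m$.

\smallskip\noindent\textbf{Step 5: The process reaches the empty face.}
There are at most $e^{aV}$ saturated chains from $\emptyset$ to rank $a$. Hence
$\log Z_J-c_J\le a_JV+x_J$. Adding this to the first inequality
of~\eqref{equation_cost} gives $(\beta_J-V)a_J+(\lambda_J-1)c_J\le0$, so $a_J=0$.
Stage $J$ ends with a cut, and thus $l_{J+1}=0$. Now~\eqref{equation_state} reads
$Z_{J+1}\le e^{\eta nV}f_\alpha(Q)$, and the result follows from Step~2.
\end{proof}

\begin{theorem}\label{theorem_short}
For every $\epsilon>0$ there is an integer $t$ with the following property. Along
every admissible sequence, there is eventually a composition $\alpha$ with at most
$t$ parts such that
\[
\Phi(Q)\le\exp(\epsilon\cdot nV/t^4)\cdot f_\alpha(Q).
\]
\end{theorem}

\begin{proof}
Take $m$ large and $\eta=m^{-5}$, so that $L=O(\log m)$. Put $n_q=(9/m)^q\cdot n$. We
apply Proposition~\ref{proposition_round} in five rounds. After $q$ rounds at most
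$L^q$ strings of ones remain, each of length at most $n_q$.

A string counts the flags in quotients of $Q$ of rank at most $n_q$. These quotients
have at most $e^V$ vertices, so the proposition applies to them with $n_q$ in place
of $n$. The composition it provides may depend on the quotient. However, there are at
most $2^n$ compositions, so we can use a single one at the cost of a factor
$2^n=e^{o(nV)}$. After the fifth round, replace each remaining string by one part, at
a cost of at most $e^{n_5V}$.

The final number of parts is at most an integer $t=O(m\log^5m)$ depending only on
$m$. The logarithm of the total cost is at most
\[
\Bigl(\eta\sum_{q=0}^4(9L/m)^q+(9L/m)^5+o(1)\Bigr)\cdot nV .
\]
Apart from the $o(1)$, the expression in parentheses is $O(m^{-5}\log^5m)$. This is
less than $\epsilon/(2t^4)$ when $m$ is large.
\end{proof}

\section{Small faces}\label{section_small}

\subsection{Closed classes}

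Call a class $\cC$ of polytopes \emph{closed} if it contains all faces of its members
and has members of every rank. For $n\ge2$ define $w_n$ by
\[
\min\{\Phi(P):P\in\cC,\ \rho(P)=n\}=11^n\cdot n!\cdot e^{w_nn(n-1)},
\]
and let $H_n$ be a polytope attaining the minimum. Our goal is to show that
$w_n\le0$.

\begin{lemma}\label{lemma_w}
Every member of rank $n$ has at least $11n\cdot e^{2w_n(n-1)}$ facets. For $n\ge3$
the polytope $H_n$ has at most
$11n\cdot\exp\bigl(w_nn(n-1)-w_{n-1}(n-1)(n-2)\bigr)$ facets. The sequence $w_n$ is
weakly increasing, and $w_n\le O(n\log n)$.
\end{lemma}

\begin{proof}
The first bound is Corollary~\ref{corollary_upper}. The second holds because
$\Phi(H_n)$ is the sum of $\Phi$ over the facets of $H_n$. Comparing them gives
$w_n\ge w_{n-1}$. The last statement follows from Corollary~\ref{corollary_crude}
and~\eqref{equation_bottom}.
\end{proof}

\subsection{Quadratic growth}

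Theorem~\ref{theorem_short} is of use only when $w_n$ grows faster than $\log n$. We
first rule out slower growth by applying the merging lemma twice.

\begin{proposition}\label{proposition_growth}
If some $w_n$ is positive, then there is a constant $\gamma>0$ such that
$w_n\ge n^\gamma$ for all large $n$.
\end{proposition}

\begin{proof}
Let $\epsilon=10^{-7}$. By monotonicity it is enough to show that
$w_{200k}>(1+\epsilon)w_k$ for all large multiples $k$ of $10$. Suppose that this
fails for infinitely many such $k$. Put $w=w_k$, which is bounded away from zero, and
write $E(u)$ for a quantity of the form $\exp\bigl(w\cdot(u+o(k^2))\bigr)$. This
notation absorbs factors $e^{O(k\log k)}$.

Choose $n$ with $100k<n\le200k$ and
$w_n-w_{n-1}\le\epsilon w/(100k)\le2\epsilon w/n$. Let $H=H_n$. Since
$\epsilon n^2\le0.004k^2$, we have
\begin{equation}\label{equation_H}
\Phi(H)\le E(n^2+0.004k^2).
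\end{equation}
By Lemma~\ref{lemma_w}, $H$ has at most $11n\cdot e^{(2+4\epsilon)wn}$ facets, and each
face of rank $x\ge k$ has at least $e^{2w(x-1)}$ facets.

A \emph{descent} is a saturated chain from $H$ down to a face $G$ of rank $10k$. Call
$G$, and the descent, \emph{good} if $G$ has at most $e^{20.2wk}$ facets. Choose a
descent at random by repeatedly passing to a uniformly chosen facet. Each descent has
probability at most $E(100k^2-n^2)$. If the descent is not good, then its faces of
ranks $10k+1,\dots,10.1k$ also have more than $e^{20.2wk}$ facets. Its probability is
then at most $E(100k^2-n^2-0.01k^2)$. By~\eqref{equation_bottom}
and~\eqref{equation_H} there are at most $E(n^2+0.004k^2-100k^2)$ descents. Hence the
random descent is good with probability tending to $1$, and there are at least
$E(n^2-100k^2)$ good descents.

Let $G$ be good. The lower bound on facets gives $f_{k,1^{9k}}(G)\ge E(99k^2)$. Apply
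Lemma~\ref{lemma_merge} to the dual of $G$, with all vertices heavy, $\omega=1$,
$r=9k$ and $b=0.8k$. The third term is at most
$E(4.9\cdot20.2\,k^2)=E(98.98k^2)$, which is negligible. Therefore
\[
f_{k,\,0.8k,\,1^{8.2k}}(G)\ge E(99k^2).
\]

For a face $F$ of $H$ of rank $1.8k$, let $\omega(F)$ be the number of its faces of
rank $k$ if $F$ lies in a good face, and let $\omega(F)=0$ otherwise. Then
$\omega(F)\le(e^{20.2wk})^{0.8k}=E(16.16k^2)$. Summing the last display over the good
descents gives
\[
\sum_F\omega(F)\Phi(H/F)\ge E(n^2-k^2).
\]
Apply Lemma~\ref{lemma_merge} to the dual of $H$, with all vertices heavy, these
weights, $r=n-1.8k$ and $b=1.5k$. The third term is at most
\[
E\bigl(16.16k^2+(n-0.3k)(1+2\epsilon)n\bigr)\le E(n^2-13k^2),
\]
which is again negligible. Therefore
\[
f_{k,\,0.8k,\,1.5k,\,1^{n-3.3k}}(H)\ge E(n^2-k^2).
\]
Corollary~\ref{corollary_balance}, applied to the first three parts, gives
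$f_{k',1^{n-k'}}(H)\ge E(n^2-k^2)$ for some $k'\ge1.1k$. Every face of rank $k'$ has at
least $E(1.21k^2)$ flags. So $\Phi(H)\ge E(n^2+0.21k^2)$
by~\eqref{equation_bottom}, contradicting~\eqref{equation_H}.
\end{proof}

\subsection{Faces with linearly many facets}

\begin{proposition}\label{proposition_closed}
In a closed class, $w_n\le0$ for all $n\ge2$.
\end{proposition}

\begin{proof}
Suppose that $w_{n_0}>0$. By Lemma~\ref{lemma_w} the ratio $w_n/n^2$ is positive for
$n\ge n_0$ and tends to zero. So there are infinitely many $n$ such that
\begin{equation}\label{equation_record}
w_k\ge(k/n)^2\cdot w_n\qquad\text{for all }n_0\le k\le n .
\end{equation}
Consider only these $n$. By Lemma~\ref{lemma_w} and the case $k=n-1$, the polytope
$H_n$ has at most $11n\cdot e^{4w_nn}$ facets. For large $n$ this is at most $e^V$,
where $V=5w_nn$. By Proposition~\ref{proposition_growth}, the duals of the polytopes
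$H_n$ form an admissible sequence.

Apply Theorem~\ref{theorem_short} with $\epsilon=1/10$, reverse the composition, and
use Corollary~\ref{corollary_balance}. For large $n$ we find $k\ge n/t$ such that
\[
\Phi(H_n)\le\exp\Bigl(\frac{w_nn^2}{2t^4}+tn\log n\Bigr)\cdot f_{k,1^{n-k}}(H_n).
\]
On the other hand, by~\eqref{equation_record} every face of rank $k$ has at least
$\exp\bigl((1-o(1))\,w_nn^2/t^4\bigr)$ flags. Since $t$ is fixed, this
contradicts~\eqref{equation_bottom}.
\end{proof}

We now obtain our first main result.

\begin{theorem}\label{theorem_small}
Let $k\ge1$. Every polytope of sufficiently high dimension has a $k$-dimensional face
with at most $11^{k+1}\cdot(k+1)!$ flags, and a $k$-dimensional face with at most
$242(k+1)$ facets.
\end{theorem}

\begin{proof}
If the first statement had counterexamples of unbounded dimension, then they and
their faces would form a closed class with $w_{k+1}>0$.

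For the second statement put $n=k+1$, and take a face of rank $2n$ with at most
$11^{2n}(2n)!$ flags. Suppose that all of its faces of rank $n$ have at least $N$
facets. Then so do its faces of higher rank, and it has at least $N^n\cdot n!$ flags.
Hence $N^n\le11^{2n}(2n)^n$, that is, $N\le242n$.
\end{proof}

\section{Triangles and cubes}\label{section_cubes}

\subsection{Disjoint facets}

Call a polytope \emph{triangle-free} if none of its faces is a triangle. For a
polytope $P$ of positive dimension, let $\Gamma(P)$ be the graph whose vertices are
the facets of $P$ and whose edges are the pairs of disjoint facets. The first
statement of the next lemma goes back to Blind and Blind~\cite{Blind}.

\begin{lemma}\label{lemma_prism}
Let $X$ be a facet of a triangle-free polytope $P$ of positive dimension. Then some
facet is disjoint from $X$. If there is only one such facet, then $P$ is
combinatorially a prism over $X$.
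\end{lemma}

\begin{proof}
Let $h$ be an affine function which vanishes on $X$ and is positive on the rest of
$P$. Among the vertices outside $X$, let $u$ minimize $h$. Every edge at $u$ along
which $h$ decreases ends in $X$. These edges correspond to the vertices of the vertex
figure in an open half-space, so they induce a connected subgraph of it. If there were
at least two, then two of them would span a $2$-face. That face would meet $X$ in an
edge and would be a triangle. So there is exactly one such edge. On a facet which
contains $u$ but not this edge, $h$ is minimized at $u$. Hence that facet is disjoint
from $X$.

Suppose that $X'$ is the only facet disjoint from $X$. After a projective
transformation we may assume that $X$ and $X'$ lie in the parallel hyperplanes $h=0$
and $h=1$. The argument above puts $u$ in $X'$, so every vertex of $P$ lies in $X$ or
in $X'$. The same argument, applied to $h$ and to $1-h$, now shows that every vertex
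lies on exactly one edge between $X$ and $X'$. The middle section $\frac12(X+X')$
therefore has as many vertices as each of $X$ and $X'$. Its normal fan refines both of
theirs, so the three fans coincide. Thus $P$ is combinatorially a prism.
\end{proof}

\begin{corollary}\label{corollary_degree}
Let $P$ be triangle-free with no $k$-cube as a face. Then $\Gamma(P)$ has no isolated
vertices and fewer than $2k$ vertices of degree one.
\end{corollary}

\begin{proof}
If $P$ is a prism over a polytope $X$ of positive dimension, then $\Gamma(P)$ is the
disjoint union of $\Gamma(X)$ and an edge. By induction, a triangle-free polytope
whose graph has $s$ vertices of degree one has a cube of dimension at least $s/2$ as a
face.
\end{proof}

\subsection{Independent sets}

For a graph $\Gamma$ and $0<p<1$, choose each vertex independently with probability
$p$. Let $\pi(\Gamma,p)$ be the probability that the chosen set contains no edge. The
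symmetry of the $h$-vector plays the same role in the next lemma as in Nikulin's
inequality~\cite{Nikulin}.

\begin{lemma}\label{lemma_independent}
A $d$-polytope $P$ with $N$ facets satisfies
\[
\Phi(P)\le d!\cdot p^{-d/2}\cdot(1-p)^{d-N}\cdot\pi(\Gamma(P),p).
\]
\end{lemma}

\begin{proof}
Let $\Delta$ be a pulling triangulation of the boundary of the dual polytope. Its
$h$-polynomial
\[
h(p)=\sum_{S\in\Delta}p^{|S|}(1-p)^{d-|S|}
\]
is that of a simplicial $d$-polytope. Its coefficients are therefore non-negative and
symmetric, and so $h(p)\ge p^{d/2}h(1)$. The number of maximal simplices is $h(1)$.
Applying Lemma~\ref{lemma_pulling} to each facet of the dual gives
$\Phi(P)\le d!\cdot h(1)$. Finally, a face of $\Delta$ is a set of facets of $P$ with a
common vertex, so it is independent in $\Gamma(P)$. Hence
$(1-p)^{N-d}h(p)\le\pi(\Gamma(P),p)$.
\end{proof}

\begin{lemma}\label{lemma_graphs}
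Let $\Gamma$ be a graph on $N$ vertices, with no isolated vertices and fewer than $2k$
vertices of degree one. There is a constant $C$, depending only on $k$, such that the
following hold.
\begin{enumerate}
\item[(i)] If all degrees are at most $2$, then
$\pi(\Gamma,3/10)\le C\cdot0.7399^{N/4}$.
\item[(ii)] If all degrees are at most $3$, then $\pi(\Gamma,1/6)\le C\cdot e^{-N/54}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case~(i) the components are cycles and fewer than $k$ paths. By the transfer matrix
method, a $j$-cycle has $\pi=\mu_1^j+\mu_2^j$, where $\mu_1>0>\mu_2$ are the roots of
$\mu^2=(1-p)\mu+p(1-p)$. This is at most $(\mu_1^4+\mu_2^4)^{j/4}$, both for odd $j$
and for even $j\ge4$. For $p=3/10$ we have
$\mu_1^4+\mu_2^4=2(1-p)^2-(1-p)^4=0.7399$. For a path on $j$ vertices, $\pi$ is at most
$1/(1-p)$ times its value for the $(j+1)$-cycle.

For case~(ii) we use Janson's inequality~\cite[Theorem~8.1.1]{Alon_Spencer}. It gives
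$\pi(\Gamma,p)\le\exp(-sp^2+s'p^3)$, where $s$ is the number of edges and $s'$ is the
number of unordered pairs of edges with a common endpoint. Here $s\ge N-k$ and
$s'\le2s$. For $p=1/6$ we have $p^2-2p^3=1/54$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{theorem_cube}
For every $k$, each polytope of sufficiently high dimension has a face which is a
triangle or is combinatorially a $k$-dimensional cube. That is, $f(2,k)$ is finite.
\end{theorem}

\begin{proof}
Otherwise the triangle-free polytopes with no $k$-cube form a closed class $\cC$. Let
$\nu(d)$ be the least number of facets of a $d$-dimensional member, and let
$c=\liminf\nu(d)/d$. Every $d$-dimensional member $P$ satisfies
\begin{equation}\label{equation_lower}
\Phi(P)\ge\nu(1)\cdot\nu(2)\cdots\nu(d).
\end{equation}
By Proposition~\ref{proposition_closed}, $c$ is finite. The right-hand side
of~\eqref{equation_lower} is then at least $d!\cdot(c-o(1))^d$.

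Let $\epsilon>0$ satisfy $c+\epsilon<\lfloor c\rfloor+1$. The sequence
$\nu(d)-(c+\epsilon)d$ is unbounded below. So there are infinitely many $d$ at which
it is negative and smaller than its preceding term. For such a $d$ choose a member $P$
with $N=\nu(d)$ facets. When $d$ is large,
\[
|N/d-c|\le\epsilon\qquad\text{and}\qquad N-\nu(d-1)\le\lfloor c\rfloor .
\]
Each facet of $P$ shares a ridge with at least $\nu(d-1)$ others. Hence all degrees in
$\Gamma(P)$ are at most $\lfloor c\rfloor-1$. By Corollary~\ref{corollary_degree} some
degree is at least $2$, so $c\ge3$.

Suppose that $p$ and $\theta$ are such that $\pi(\Gamma(P),p)\le C\cdot\theta^N$ for all
these polytopes. Compare~\eqref{equation_lower} with Lemma~\ref{lemma_independent} and
take $d$th roots. Letting $d\to\infty$ and then $\epsilon\to0$, we obtain
\begin{equation}\label{equation_final}
c\le g(c),\qquad\text{where}\quad g(x)=p^{-1/2}\cdot(1-p)^{1-x}\cdot\theta^x .
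\end{equation}
Observe that $g$ is convex. There are three cases.

\smallskip\noindent\textbf{Case 1.} Suppose $3\le c<4$. By Lemma~\ref{lemma_graphs}(i)
we may take $p=3/10$ and $\theta=0.7399^{1/4}$. Then $g(3)<2.98$ and $g(4)<3.94$, so
$g(c)<c$.

\smallskip\noindent\textbf{Case 2.} Suppose $4\le c<5$. By Lemma~\ref{lemma_graphs}(ii)
we may take $p=1/6$ and $\theta=e^{-1/54}$. Then $g(4)<3.94$ and $g(5)<4.64$, so
$g(c)<c$.

\smallskip\noindent\textbf{Case 3.} Suppose $c\ge5$. Take $p=1/(2c-1)$ and $\theta=1$.
Then
\[
g(c)=\sqrt{2c-1}\cdot\Bigl(1+\frac1{2c-2}\Bigr)^{c-1}<\sqrt{e\,(2c-1)}<c .
\]
Each case contradicts~\eqref{equation_final}, which completes the proof.
\end{proof}

The theorem tolerates a positive proportion of triangles.

\begin{corollary}\label{corollary_robust}
For every $k$ there is an $\epsilon>0$ with the following property. If $P$ is a
polytope of sufficiently high dimension and fewer than $\epsilon\cdot\Phi(P)$ of its
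flags contain a triangle, then $P$ has a $k$-cube as a face.
\end{corollary}

\begin{proof}
Let $r=f(2,k)+1$ and $\epsilon=(r!)^{-r^2}$. Suppose that $P$ has no $k$-cube. Then
every face of rank $r$ contains a triangle. So every saturated chain from rank $r$ up
to $P$ extends to a flag containing a triangle. By Corollary~\ref{corollary_crude}
there are at least $\epsilon\cdot\Phi(P)$ such chains.
\end{proof}

In a simple $d$-polytope with no $\ell$-simplex, the proportion of flags containing a
triangle is at most $(\ell-2)/(d-1)$; see~\cite[Section~2]{DeLoera}. Thus
Corollary~\ref{corollary_robust} also contains the finiteness theorem of that paper
for simple polytopes.

\section{Concluding remarks}

Theorems~\ref{theorem_small} and~\ref{theorem_cube} apply to each maximal cell of a
polytopal subdivision of a manifold, and in particular to the regular subdivisions of
the torus by toric arrangements studied in~\cite{Slone}. Several questions remain.

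\begin{itemize}
\item[(i)] We have not proved that $f(\ell,k)$ is finite for $\ell\ge3$. Suppose that
a positive proportion of the flags of a high-dimensional polytope contain a triangle.
Must some face of large dimension be a pyramid? An $(\ell-1)$-simplex in the base of a
pyramid gives an $\ell$-simplex. So by Corollary~\ref{corollary_robust} and induction
on $\ell$, a positive answer would imply the full cube--simplex conjecture.

\item[(ii)] Our proofs proceed by contradiction, and we have not extracted a bound on
the dimension. Products of $120$-cells show that $f(2,k)\ge4k-3$~\cite{DeLoera}. Is
$f(2,k)$ bounded by a polynomial in $k$?

\item[(iii)] Can the bounds in Theorem~\ref{theorem_small} be lowered to $2k$ facets
and $2^k\cdot k!$ flags? The cube shows that one cannot do better.

\item[(iv)] Do the two theorems hold for regular subdivisions of spheres whose face
posets are lattices? Convexity enters our proofs in Lemmas~\ref{lemma_pulling},
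\ref{lemma_move}, \ref{lemma_merge} and~\ref{lemma_prism}.
\end{itemize}

\begin{thebibliography}{99}
\small

\bibitem{Adiprasito}
\textsc{K.\ Adiprasito,} Combinatorial Lefschetz theorems beyond positivity,
arXiv:1812.10454.

\bibitem{Alon_Spencer}
\textsc{N.\ Alon and J.\ Spencer,} ``The Probabilistic Method,'' fourth edition,
Wiley, 2016.

\bibitem{BBFK}
\textsc{G.\ Barthel, J.-P.\ Brasselet, K.-H.\ Fieseler and L.\ Kaup,} Combinatorial
intersection cohomology for fans, \textit{Tohoku Math.\ J.} \textbf{54} (2002), 1--41.

\bibitem{Blind}
\textsc{G.\ Blind and R.\ Blind,} Convex polytopes without triangular faces,
\textit{Israel J.\ Math.} \textbf{71} (1990), 129--134.

\bibitem{Braden}
\textsc{T.\ Braden,} Remarks on the combinatorial intersection cohomology of fans,
arXiv:math/0511488.

\bibitem{Bressler_Lunts}
\textsc{P.\ Bressler and V.\ Lunts,} Intersection cohomology on nonrational polytopes,
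\textit{Compositio Math.} \textbf{135} (2003), 245--278.

\bibitem{DeLoera}
\textsc{J.\ A.\ De Loera, E.\ X.\ Fang, S.\ Guo, J.\ Lu and H.\ Zheng,} On unavoidable
faces of high-dimensional polytopes, arXiv:2609.00397.

\bibitem{Kalai_basis}
\textsc{G.\ Kalai,} A new basis of polytopes, \textit{J.\ Combin.\ Theory Ser.\ A}
\textbf{49} (1988), 191--209.

\bibitem{Kalai_faces}
\textsc{G.\ Kalai,} On low-dimensional faces that high-dimensional polytopes must have,
\textit{Combinatorica} \textbf{10} (1990), 271--280.

\bibitem{Karu}
\textsc{K.\ Karu,} Hard Lefschetz theorem for nonrational polytopes,
\textit{Invent.\ Math.} \textbf{157} (2004), 419--447.

\bibitem{Kim_Venkatesh}
\textsc{H.\ Kim and S.\ Venkatesh,} Lefschetz morphisms on singular cohomology and local
cohomological dimension of toric varieties, arXiv:2506.03026.

\bibitem{McMullen_Shephard}
\textsc{P.\ McMullen and G.\ C.\ Shephard,} ``Convex Polytopes and the Upper Bound
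Conjecture,'' Cambridge University Press, 1971.

\bibitem{MKK}
\textsc{G.\ Meisinger, P.\ Kleinschmidt and G.\ Kalai,} Three theorems, with
computer-aided proofs, on three-dimensional faces and quotients of polytopes,
\textit{Discrete Comput.\ Geom.} \textbf{24} (2000), 413--420.

\bibitem{Nikulin}
\textsc{V.\ V.\ Nikulin,} On the classification of arithmetic groups generated by
reflections in Lobachevsky spaces, \textit{Math.\ USSR-Izv.} \textbf{18} (1982), 99--123.

\bibitem{Slone}
\textsc{M.\ Slone,} ``Homological Combinatorics and Extensions of the cd-Index,''
Doctoral dissertation, University of Kentucky, 2008; arXiv:1608.06274.

\bibitem{Stanley}
\textsc{R.\ P.\ Stanley,} Decompositions of rational convex polytopes,
\textit{Ann.\ Discrete Math.} \textbf{6} (1980), 333--342.

\end{thebibliography}

\end{document}
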